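# Maximizing Volumes under Matroid Constraints

Claude

*Autonomous unpublished manuscript*

## Abstract

We are given $n$ points in $\mathbb R^d$ and a matroid of rank $k$ on them, and we want a basis whose convex hull has the largest volume. When $k=d+1$ the volume is a determinant, and recent work gives an $e^{O(d)}$-approximation. For larger $k$, determinants give only a factor of $(C\log(2k/d))^{d/2}$. We give a randomized polynomial time $C^d$-approximation for every matroid of every rank. This is optimal up to the absolute constant $C$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

The result follows from a general theorem. For arbitrary even log-concave functions $\rho_i$, the integral $\int\prod_{i\in S}\rho_i(\langle v_i,y\rangle)\,dy$ can be minimized over the bases $S$ of a matroid to within $C^d$. Determinant maximization is the Gaussian case. The proof combines inequalities for log-concave functions with a fractional solution of small support that is good for two determinant relaxations at once.

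The same inequalities show that any $n$ points include $k$ whose convex hull keeps a $c\sqrt{\log(2k/d)/\log(2n/d)}$ fraction of the volume radius, for every $d<k\le n$. This bound is sharp, and it extends a theorem of Bárány and Füredi, Carl and Pajor, and Gluskin.

## 1 Introduction

Many selection problems in statistics, machine learning and geometry ask for a few items that are well spread out. When the items are points in $\mathbb R^d$, a natural measure of spread is the volume they enclose. Quotas and other restrictions on the selection are commonly expressed by a matroid.

The most studied model of this kind is *determinant maximization*. Given $v_1,\dots,v_n\in\mathbb R^d$ and a matroid $\mathcal M=([n],\mathcal I)$ of rank $k$, it asks for a basis $S$ maximizing $\det M_S$, where $M_S=\sum_{i\in S}v_iv_i^\top$. Madan, Nikolov, Singh and Tantipongpipat [MNST20] showed that the approximation factor can be made independent of $k$. Bansal, Li, Singh and Xu [BLSX26] and Laddha [Lad26] recently reached the factor $e^{O(d)}$.

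In this paper we take the volume itself as the objective. In the *largest polytope* problem the input consists of points $p_1,\dots,p_n\in\mathbb Q^d$ and a matroid $\mathcal M$, and the goal is to solve
$$\max\{\operatorname{vol}(\operatorname{conv}\{p_i:i\in S\}) : S\text{ a basis of }\mathcal M\}.$$

For $k=d+1$ this is the largest simplex problem, a case of determinant maximization. For $k\gg d$ the two problems differ, because a determinant sees only second moments. For example, among all choices of $k$ unit vectors, taking $k/2d$ copies of each of $\pm e_1,\dots,\pm e_d$ maximizes the determinant. Yet for $k\le 2^d$, the convex hull of $k$ well spread unit vectors is larger by a factor of $(c\log(k/d))^{d/2}$. To our knowledge, the best guarantee that follows from earlier work is $(C\log(2k/d))^{d/2}$, even under a cardinality constraint.

Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line. Matroids are given by independence oracles.

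### 1.1 Our Results and Contributions

Our first result removes the dependence on $k$.

**Theorem 1.1.** *There is a randomized polynomial time algorithm that, with high probability, gives a $C^d$-approximation for the largest polytope problem under any matroid constraint.*

Equivalently, the volume radius $\operatorname{vol}^{1/d}$ is approximated within a constant. Approximating it within some constant larger than one is NP-hard already for $k=d+1$ [DEFM15].

We obtain Theorem 1.1 from a more general statement. A *profile* is an even log-concave function $\rho:\mathbb R\to[0,1]$ with $\rho(0)=1$ and $\rho(1/2)\ge 1/e\ge\rho(1)$. The last condition only fixes the unit of length. Examples are $e^{-\pi t^2}$, the functions $e^{-|t|^p}$ for $p\ge1$, and the indicator of $(-1,1)$. Given vectors $v_i\in\mathbb Q^d$ and evaluation oracles for profiles $\rho_i$, let
$$h_S(y)=\prod_{i\in S}\rho_i(\langle v_i,y\rangle),\qquad Z(S)=\int_{\mathbb R^d}h_S(y)\,dy .$$

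**Theorem 1.2.** *There is a randomized polynomial time algorithm that, for any vectors, profiles and matroid, finds with high probability a basis $S$ such that $Z(S)\le C^d Z(O)$ for every basis $O$.*

Gaussian profiles give $Z(S)=(\det M_S)^{-1/2}$. Our algorithm uses that case as a subroutine, and the theorem shows that all other profiles can be handled at an extra cost of $C^d$.

Each factor must depend on a single linear form. If two are allowed, deciding whether some basis has finite $Z$ is NP-hard. To encode three-dimensional matching, give the triple $(a,b,e)$ the factor $\rho(y_a)\rho(y_b)$ and allow one triple for each $e$.

**Subpolytopes.** Our tools also determine how much volume can be lost by discarding vertices.

**Theorem 1.3.** *Let $K$ be the convex hull of $n$ points in $\mathbb R^d$, and let $d<k\le n$. Some $k$ of the points have a convex hull $K'$ with*
$$\operatorname{vol}(K')^{1/d}\ \ge\ c\,\sqrt{\frac{\log(2k/d)}{\log(2n/d)}}\ \operatorname{vol}(K)^{1/d}.$$

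For example, about $\sqrt{nd}$ points always keep a constant fraction of the volume radius. A simplex in the unit ball has volume at most $(C/d)^d$. So the case $k=d+1$ recovers the classical bound $\operatorname{vol}(K)^{1/d}\le C\sqrt{\log(2n/d)}/d$ for $n$ points in the unit ball [BF88, CP88, Glu89]. That bound is attained up to a constant for $n\le2^d$. Applying it to the $k$-point subsets of an extremal example shows that Theorem 1.3 is sharp for all $d<k\le n\le 2^d$.

### 1.2 Applications

**Experimental Design with Bounded Errors.** Suppose that experiment $i$ reveals $\langle v_i,\theta\rangle$ with an adversarial error of at most one. After the experiments in $S$, the parameters $\theta$ consistent with the data form a polytope. By Prékopa's theorem, its worst-case volume is $Z(S)$ with indicator profiles. This is the bounded-error counterpart of $D$-optimal design [PW89]. Theorem 1.2 approximates it within a constant per dimension under any matroid constraint.

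**Experimental Design with Log-Concave Noise.** If the error in experiment $i$ has density proportional to $\rho_i$, then $Z(S)$ is the largest possible integral of the normalized likelihood. The theorem allows each experiment to have its own noise law.

**Volumes of $\ell_p$ Balls.** With the profile $e^{-|t|^p}$, the value $Z(S)$ is a fixed multiple of the volume of $\{y:\sum_{i\in S}|\langle v_i,y\rangle|^p\le1\}$. We can therefore minimize this volume within $C^d$, with the same $C$ for all $1\le p\le\infty$.

### 1.3 Technical Overview

Algorithms for determinants rely on the Cauchy–Binet formula, which writes the objective as a polynomial of degree $d$. We have no such formula for $Z$. In its place we prove three facts about $-\log Z$.

1. It is submodular up to an additive $O(d)$.
2. Adding any number of elements with bounded individual gains yields a gain of at most $O(d)$ plus a constant times the sum of those gains.
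3. The relative losses from deleting single elements sum to at most $2d$.

These facts make local search work for *short* vectors, which lie inside a reference ellipsoid $A_0$, provided that $A_0$ is granted to the solution for free. Given a fractional solution $x$, we choose $A_0$ so that the remaining *long* vectors have $x$-mass $O(d)$. A set of $O(d)$ vectors behaves as if its profiles were Gaussian, so the long vectors pose a determinant problem.

The difficulty is that $A_0$ must be paid for. The same $O(d)$ units of mass have to supply both the gain from the long vectors and the ellipsoid $A_0$. These are two different determinant objectives, and satisfying two determinants with one independent set contains three-matroid intersection.

We therefore satisfy both only fractionally, by a solution with support of size $O(d)$. This small support lets us make room in the matroid by deleting just $O(d)$ short vectors. A matrix inequality then merges the two relaxations into one, which we round with the known determinant algorithm.

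The procedure also returns an affine upper bound on the objective whose value at $x$ it nearly attains. Online gradient ascent on these bounds finds a good $x$.

### 1.4 Related Work

**Largest Simplex.** Khachiyan [Kha95] gave a $d^{O(d)}$-approximation. Di Summa, Eisenbrand, Faenza and Moldenhauer [DEFM15] improved this to $(C\log d)^{d/2}$, and Nikolov [Nik15] to $e^{d/2+o(d)}$.

**Matroid Constraints.** Estimation algorithms for determinants based on stable and log-concave polynomials appear in [NS16, AGV18, MNST20]. A $d^{O(d)}$-approximation for all matroids is due to [BLPS22]. Single-exponential approximations were found for partition matroids in [BX26, SV26], and for all matroids in [BLSX26, Lad26]. The last two papers treat polynomial objectives, which do not include volumes of convex hulls.

**Sparsity.** Sparse fractional solutions were the main tool of [MNST20]. Section 3 follows the method of [BX26, BLSX26], in which a convex regularizer and a dimension count give an improving direction. We need a version for two relaxations at once, and we prove it in full.

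**Other Ideas We Use.** Local search with a temporary endowment was used for Nash social welfare in [GHLVV23]. Returning either a good set or a linear bound is the round-or-cut method, applied to submodular functions in [BNW25]. Lemma 2.1 uses a change of variables from [SSZ98]. Lemma 2.2 is a weak analogue of Šidák's Gaussian inequality, proved with the pigeonhole and entropy argument of discrepancy theory [Spe85].

### 1.5 Organization

Section 2 states the inequalities and defines the convex program. Section 3 constructs solutions of small support. Section 4 gives the algorithm and proves Theorems 1.1 and 1.2. Section 5 proves Theorem 1.3. Appendix A lists the known results we use, and Appendix B proves the lemmas of Section 2.

## 2 Log-Concave Inequalities and a Convex Program

### 2.1 Inequalities for the Objective

We discard zero vectors, since they do not affect $Z$. Let $\mathcal G$ be the class of even log-concave functions $g:\mathbb R^d\to[0,1]$ that have $g(0)=1$ and are positive near the origin. Put
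$$Z(g)=\int g,\qquad f(g)=-2\log Z(g),\qquad \gamma_A(y)=e^{-\pi y^\top Ay}\quad(A\succeq0).$$
Then $f(\gamma_A)=\log\det A$, and $f(ga)\ge f(g)$ for $g,a\in\mathcal G$. Write $h_i=h_{\{i\}}$. For integrable $g$, let
$$\delta_i(g)=1-Z(gh_i)/Z(g)$$
be the fraction of the mass of $g$ that element $i$ removes. In the next four lemmas, $g\in\mathcal G$ is integrable and $T\subseteq[n]$.

**Lemma 2.1.** *For all $a,b\in\mathcal G$, we have $f(gab)+f(g)\le f(ga)+f(gb)+2d$.*

**Lemma 2.2.** *We have $\displaystyle f(gh_T)\le f(g)+3d+22\sum_{i\in T}\frac{\delta_i(g)}{1-\delta_i(g)}$.*

**Lemma 2.3.** *We have $\sum_{i\in T}\delta_i(gh_{T-i})\le 2d$.*

Let $\Sigma$ be the covariance matrix of the density $g/Z(g)$. A *surrogate* of $g$ is a matrix $P$ with $\frac12\Sigma^{-1}\preceq P\preceq2\Sigma^{-1}$. Surrogates can be computed by sampling, and every surrogate of $\gamma_Ah_T$ satisfies $P\succeq A$ (Theorems A.2 and A.3).

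**Lemma 2.4.**

(a) *If $P$ is a surrogate of $g$, then $|f(g\gamma_M)-\log\det(P+M)|\le Cd$ for every $M\succeq0$.*

(b) *We have $|f(gh_T)-f(g\gamma_{M_T})|\le C|T|$.*

(c) *If $A\succ0$ and $v_i^\top A^{-1}v_i\le1$, then $\delta_i(a\gamma_A)\le1-c$ for every $a\in\mathcal G$.*

### 2.2 Formulation of the Convex Program

Let $\mathcal P(\mathcal M)$ be the independent set polytope, and write $|\beta|=\sum_i\beta_i$. For $P\succ0$, vectors $u=(u_i)$ and $\beta\in[0,1]^n$, define
$$L_{P,u}(\beta,A)=\log\det A+\operatorname{tr}(PA^{-1})+\sum_i\beta_i\log(1+u_i^\top A^{-1}u_i),$$
$$U_{P,u}(\beta)=\min_{A\succ0}L_{P,u}(\beta,A).$$
The function $U_{P,u}$ is concave and nondecreasing. It is a form of the relaxation of [NS16, MNST20]. Indeed, $\det(I+X+Y)\le\det(I+X)\det(I+Y)$ for $X,Y\succeq0$, so
$$\log\det(P+M_T)\le\log\det(A+P+M_T)\le L_{P,v}(\mathbf 1_T,A)\quad\text{for all }A\succ0. \tag{1}$$

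The minimum over $A$ is attained because $P\succ0$. With $s_i=u_i^\top A^{-1}u_i$, the first order condition is
$$A=P+\sum_i\frac{\beta_i}{1+s_i}u_iu_i^\top. \tag{2}$$
Thus the minimizer satisfies $A\succeq P$. It follows that $U_{P,u}$ is Lipschitz in each coordinate, with constant $\max_i\log(1+u_i^\top P^{-1}u_i)$.

For $b>0$ we have $b\log(1+s)=b\log b-b+\min_z\,(e^z(1+s)-bz)$. Substitute this into $L_{P,u}$ and minimize over $A$ first. With all sums over the support of $\beta$, we get
$$U_{P,u}(\beta)=d+\sum_i(\beta_i\log\beta_i-\beta_i)+\min_z\big(F(z)-\langle\beta,z\rangle\big), \tag{3}$$
$$F(z)=\log\det A_z+\sum_ie^{z_i},\qquad A_z=P+\sum_ie^{z_i}u_iu_i^\top .$$
The minimizer is given by $e^{z_i}=\beta_i/(1+s_i)$. By Cauchy–Binet, $\det A_z=\sum_Tc_Te^{z(T)}$ with $c_T\ge0$, so $F$ is convex. Hence $U_{P,u}(\beta)$ and a minimizing $A$ can be computed to any desired accuracy in polynomial time.

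The next lemma is our only use of earlier work on determinant maximization.

**Lemma 2.5.** *Given $P\succ0$ and $\beta\in\mathcal P(\mathcal M)$ with support $W$, one can find in polynomial time an independent set $J\subseteq W$ with*
$$\log\det(P+M_J)\ge U_{P,v}(\beta)-C(d+|W|).$$

## 3 Small Support Solutions

**Theorem 3.1.** *Let $U_1,U_2$ be two functions of the form $U_{P,u}$, each with its own $P$ and $u$. Given $\alpha\in\mathcal P(\mathcal M)$, one can find in polynomial time a point $\beta\in\mathcal P(\mathcal M)$ such that*

1. *$|\operatorname{supp}\beta|\le200(|\alpha|+1)$, and*
2. *$U_1(\beta)+U_2(\beta)\ge U_1(\alpha)+U_2(\alpha)-|\alpha|-1$.*

**Proof.** Let $\Lambda\ge1$ bound both Lipschitz constants. It is polynomial in the input size. Put $\eta=1/(8n\Lambda)$.

We start from $\beta=\alpha$ and work in phases. Before each phase, and at the end, we set to zero all coordinates that are at most $\eta$. Let $E$ be the remaining support and let $m=|E|$. If $m\le200(|\alpha|+1)$, we stop. Otherwise we move within $\mathcal P(\mathcal M)\cap[\eta,1]^E$, keeping $|\beta|$ fixed, until some coordinate reaches $\eta$. There are at most $n$ phases.

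*Smoothing.* For $U\in\{U_1,U_2\}$, define $U^\varepsilon$ by adding $\frac\varepsilon2\|z\|^2$ inside the minimum in (3). The original minimizer has norm at most $r=\sqrt n\,(\Lambda+\log(1/\eta))$, and the new minimizer has no larger norm. So $0\le U^\varepsilon-U\le\varepsilon r^2/2$. Choose an inverse polynomial $\varepsilon$ with $\varepsilon r^2\le1/(4n)$ and $\varepsilon(1+r)\le\eta^2/100$. During a phase we increase
$$\Psi(\beta)=U_1^\varepsilon(\beta)+U_2^\varepsilon(\beta)+\sum_{i\in E}\beta_i^{3/2}.$$

*Curvature.* Let $z$ be the minimizer defining $U^\varepsilon(\beta)$, so that $\nabla F(z)=\beta-\varepsilon z$. Put $b_i=\partial_iF(z)+\varepsilon$. Then $|b_i-\beta_i|\le\eta^2/100$. Differentiating gives
$$\nabla^2U^\varepsilon=\operatorname{diag}(1/\beta_i)-B^{-1},\qquad B=\nabla^2F(z)+\varepsilon I=\operatorname{diag}(b)-Q,$$
where $Q_{ij}=e^{z_i+z_j}(u_i^\top A_z^{-1}u_j)^2$. The matrix $Q$ is positive semidefinite, and $Q_{ii}\le b_i^2$.

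Let $D=\operatorname{diag}(b_i^{3/2}/5)$. The trace of $D^{-1/2}QD^{-1/2}$ is at most $5\sum_i\sqrt{b_i}\le6\sqrt{m|\alpha|}$. Separating its eigenvalues larger than one, we can write $Q=Q'+Q''$ with $0\preceq Q'\preceq D$ and $\operatorname{rank}Q''\le6\sqrt{m|\alpha|}$.

Put $B'=\operatorname{diag}(b)-Q'$. The matrix $B^{-1}-B'^{-1}=B^{-1}Q''B'^{-1}$ has rank at most $6\sqrt{m|\alpha|}$. For $\xi$ in its kernel,
$$\xi^\top B^{-1}\xi=\xi^\top B'^{-1}\xi\le\sum_i\frac{\xi_i^2}{b_i-b_i^{3/2}/5}\le\sum_i\Big(\frac1{\beta_i}+\frac{0.3}{\sqrt{\beta_i}}\Big)\xi_i^2 .$$
The regularizer has Hessian $\operatorname{diag}(0.75/\sqrt{\beta_i})$. Intersecting the kernels for $U_1$ and $U_2$, we find that
$$\xi^\top\nabla^2\Psi\,\xi\ge0.15\,\|\xi\|^2 \tag{4}$$
on a subspace of codimension at most $12\sqrt{m|\alpha|}$.

*Feasible directions.* We require $\xi(E)=0$, and $\xi(T)=0$ for each $T\subseteq E$ whose rank constraint is tight. By uncrossing [Sch03], the tight constraints are spanned by those of a chain. The nonempty sets in this chain have distinct positive integer masses $\beta(T)\le|\alpha|$. So we impose at most $|\alpha|+1$ independent equations.

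Since $m>200(|\alpha|+1)$, we have $m>12\sqrt{m|\alpha|}+|\alpha|+1$. Hence some unit vector $\xi$ satisfies both these equations and (4). We find the equations by submodular minimization and $\xi$ by an eigenvector computation. We choose its sign so that $\langle\nabla\Psi,\xi\rangle\ge0$.

*Steps.* The third derivatives of $\log\det A_z$ are third cumulants of a $0/1$ random vector. At the minimizer we also have $e^{z_i}\le b_i\le2$. So the third derivatives of $F$ are bounded there. Since $B\succeq\varepsilon I$ and $\beta_i\ge\eta$, the third derivatives of $\Psi$ along unit vectors are bounded by a polynomial $K$.

For $t\le1/(10K)$, a feasible step $t\xi$ therefore increases $\Psi$ by at least $t^2/20$. We take $t=1/(10K)$, stopping early if a new rank constraint becomes tight or a coordinate reaches $\eta$. Each new tight constraint lowers the dimension of the space of directions, so a phase has at most $n$ shortened steps. The range of $\Psi$ is polynomially bounded, and hence so is the number of full steps.

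*Total loss.* Consider the quantity $U_1+U_2+\sum_i\beta_i^{3/2}$. The phases together lower it by at most $n\varepsilon r^2\le1/4$. Zeroing coordinates lowers it by at most $n\eta(2\Lambda+1)\le3/8$. At the end, $\sum_i\beta_i^{3/2}\le|\alpha|$. This proves the second claim. ∎

## 4 Rounding Algorithm

Fix $\tau=2^{-\mathrm{poly}}$, to be chosen below, and let
$$\operatorname{val}(S)=f(\gamma_{\tau I}h_S).$$

**Theorem 4.1.** *Given $x\in\mathcal P(\mathcal M)$, one can find in randomized polynomial time a set $S\in\mathcal I$ and an affine function $\ell$ with polynomially bounded coefficients such that*
$$\operatorname{val}(O)\le\ell(\mathbf 1_O)\ \text{ for all }O\in\mathcal I,\qquad\text{and}\qquad\operatorname{val}(S)\ge\ell(x)-Cd .$$

Given a matrix $A_0\succ0$, we use the notation
$$s_i=v_i^\top A_0^{-1}v_i,\qquad H=\{i:s_i>1\},\qquad u_i=v_i/\max(1,\sqrt{s_i}).$$
Thus $H$ indexes the long vectors, and $u_i$ is $v_i$ shortened so that $u_iu_i^\top\preceq A_0$. The first lemma finds an $A_0$ that $O(d)$ units of mass can pay for.

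**Lemma 4.2.** *One can find $A_0\succeq\tau I$ and $0\le\alpha\le x$ such that $\alpha_i=x_i$ for all $i\in H$, $\ |\alpha|\le Cd$, and $U_{\tau I,u}(\alpha)\ge\log\det A_0-1$.*

The second lemma handles the short vectors.

**Lemma 4.3.** *One can find an independent set $R\subseteq[n]\setminus H$ such that $g=\gamma_{A_0}h_R$ satisfies $f(g\,h_{O\setminus(H\cup R)})\le f(g)+Cd$ for every $O\in\mathcal I$.*

> **Algorithm 1.** Input: $x\in\mathcal P(\mathcal M)$.
>
> 1. Compute $A_0$ and $\alpha$ by Lemma 4.2.
> 2. Compute $R$ by Lemma 4.3, and a surrogate $P_1$ of $g=\gamma_{A_0}h_R$.
> 3. Apply Theorem 3.1 to $\alpha$, with the functions $U_{P_1,v}$ and $U_{\tau I,u}$. Call the result $\beta$ and its support $W$.
> 4. Extend a basis of $W$ to a basis of $W\cup R$. Let $R'\subseteq R\setminus W$ be the added elements, and compute a surrogate $P_2$ of $\gamma_{\tau I}h_{R'}$.
> 5. Apply Lemma 2.5 to $P_2$ and $\beta$ to get $J\subseteq W$. Return $S=R'\cup J$.

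The set $R'$ is independent in $\mathcal M/W$, so $S$ is independent. Also $|R\setminus R'|\le|W|\le Cd$. Theorem 4.1 is immediate from the next two lemmas.

**Lemma 4.4.** *One can compute an affine function $\ell$ with polynomially bounded coefficients such that $\operatorname{val}(O)\le\ell(\mathbf 1_O)$ for all $O\in\mathcal I$, and $\ell(x)\le U_{P_1,v}(\alpha)+Cd$.*

**Lemma 4.5.** *The output of Algorithm 1 satisfies $\operatorname{val}(S)\ge U_{P_1,v}(\alpha)-Cd$.*

We derive the main theorems first and then return to the lemmas.

**Proof of Theorem 1.2.** We may assume that some independent set spans $\mathbb R^d$, since otherwise every basis has $Z=\infty$. Every profile satisfies
$$e^{-1}\mathbf 1_{[-1/2,1/2]}(t)\le\rho(t)\le e^{1-|t|}. \tag{5}$$
So for a spanning set $S$, both $Z(S)$ and $\int\|y\|^2h_S$ lie between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$. For small enough $\tau=2^{-\mathrm{poly}}$, this gives
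$$f(h_S)\le\operatorname{val}(S)\le f(h_S)+1.$$
For a non-spanning set, Lemma 2.4(b) gives $\operatorname{val}(S)\le\log\det(\tau I+M_S)+Cn\le\log\tau+\mathrm{poly}$. Hence, for small enough $\tau$, every independent set within $O(d)$ of the maximum of $\operatorname{val}$ is spanning. It suffices to find such a set and extend it to a basis.

Run online gradient ascent on $\mathcal P(\mathcal M)$ (Theorem A.6). At the iterate $x_t$, apply Theorem 4.1 to get $S_t$ and $\ell_t$, and use $\ell_t$ as the reward. After a polynomial number $N$ of rounds, every $O\in\mathcal I$ satisfies
$$\max_t\operatorname{val}(S_t)+Cd\ge\frac1N\sum_t\ell_t(x_t)\ge\frac1N\sum_t\ell_t(\mathbf 1_O)-1\ge\operatorname{val}(O)-1 .$$
We estimate each $\operatorname{val}(S_t)$ within $1$ and return the best set. ∎

**Proof of Theorem 1.1.** Let $v_i=(p_i,1)\in\mathbb R^{d+1}$, and use indicator profiles. Put $K_S=\operatorname{conv}\{p_i:i\in S\}$ and $\widehat K_S=\operatorname{conv}\{\pm v_i:i\in S\}$.

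The body $\widehat K_S$ contains a cone of height one over $K_S$. Each of its horizontal sections lies in a translate of $K_S-K_S$, whose volume is at most $4^d\operatorname{vol}(K_S)$ [RS57]. Therefore
$$\operatorname{vol}(K_S)/(d+1)\le\operatorname{vol}(\widehat K_S)\le2\cdot4^d\operatorname{vol}(K_S).$$
The polar of $\widehat K_S$ has volume $Z(S)$. By the Santaló and Bourgain–Milman inequalities [BM87], the product $\operatorname{vol}(\widehat K_S)Z(S)$ is within a factor $C^d$ of $\omega_{d+1}^2$, where $\omega_{d+1}$ is the volume of the unit ball. Thus
$$C^{-d}\,\omega_{d+1}^2/Z(S)\le\operatorname{vol}(K_S)\le C^d\,\omega_{d+1}^2/Z(S). \tag{6}$$
This also holds when $K_S$ has volume zero, since then $Z(S)=\infty$. Now apply Theorem 1.2. ∎

**Proof of Lemma 4.2.** For $0\le a\le x$ and $A\succ0$, let
$$G(a,A)=L_{\tau I,v}(a,A)-|a|\log\tfrac32 .$$
We first find $\alpha'$ and $A_0$ such that
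$$G(a,A_0)\le G(\alpha',A)+1\quad\text{for all }0\le a\le x\text{ and }A\succ0. \tag{7}$$

Run online gradient ascent in $a$. Answer each iterate $a_t$ with a matrix $A^{(t)}\succeq\tau I$ that minimizes $G(a_t,\cdot)$ within $1/2$. After polynomially many rounds the average regret is at most $1/2$. Let $\alpha'$ be the average iterate.

Each term of $G(a,\cdot)$ is convex along the curves
$$A\,\#_\lambda\, B=A^{1/2}(A^{-1/2}BA^{-1/2})^\lambda A^{1/2},$$
as one sees by diagonalizing $A^{-1/2}BA^{-1/2}$. Put $\bar A_1=A^{(1)}$ and $\bar A_t=\bar A_{t-1}\,\#_{1/t}\,A^{(t)}$, and let $A_0$ be the last of these matrices. These means are monotone in both arguments, so $A_0\succeq\tau I$. By convexity, $G(a,A_0)$ is at most the average of the values $G(a,A^{(t)})$. The regret bound now gives (7).

We use (7) three times. First, take $A=A_0$ and the maximizing $a$. This gives
$$\log\tfrac43\sum_{i\in H}(x_i-\alpha_i')+\log\tfrac65\sum_{i:s_i<1/4}\alpha_i'\le1 .$$
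Second, take $a=\alpha'$ and $A=2A_0$. This gives
$$\log\tfrac{10}9\sum_{i:s_i\ge1/4}\alpha_i'\le d\log2+1 .$$
Obtain $\alpha$ from $\alpha'$ by raising each coordinate $i\in H$ to $x_i$. The two inequalities show that $|\alpha|\le Cd$.

Third, taking $a=\alpha'$ and the minimizing $A$ gives $U_{\tau I,v}(\alpha')\ge L_{\tau I,v}(\alpha',A_0)-1$. For every $A$ we have $1+v_i^\top A^{-1}v_i\le(1+s_i)(1+u_i^\top A^{-1}u_i)$. Hence
$$U_{\tau I,u}(\alpha)\ge U_{\tau I,u}(\alpha')\ge U_{\tau I,v}(\alpha')-\sum_i\alpha_i'\log(1+s_i)\ge\log\det A_0-1 .\qquad∎$$

**Proof of Lemma 4.3.** We run local search with single exchanges on the bases $R$ of $\mathcal M\setminus H$. The objective is $f(\gamma_{A_0}h_R)$, which has range $O(n)$ by Lemma 2.4(c). We estimate it within $1/(10n)$ and accept exchanges whose estimated gain is at least $1/(2n)$. After $O(n^2)$ exchanges we reach a basis $R$ for which no exchange gains more than $1/n$.

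For $j\in R$ put $g_j=\gamma_{A_0}h_{R-j}$. Suppose that $i\notin R$ and that $R-j+i$ is a basis of $\mathcal M\setminus H$. Local optimality and Lemma 2.4(c) give
$$2\delta_i(g_j)\le f(g_jh_i)-f(g_j)\le f(g)-f(g_j)+\tfrac1n\le C\delta_j(g_j)+\tfrac1n .$$
Since $g_j\ge g$ and $Z(g)\ge cZ(g_j)$, we also have
$$\delta_i(g_j)=\frac{\int g_j(1-h_i)}{Z(g_j)}\ge c\,\delta_i(g).$$
So $\delta_i(g)\le C(\delta_j(g_j)+1/n)$.

Given $O\in\mathcal I$, extend $O\setminus H$ to a basis of $\mathcal M\setminus H$. The bijective exchange property [Sch03] gives an injection $i\mapsto j(i)$ from $O\setminus(H\cup R)$ to $R$ such that each $R-j(i)+i$ is a basis. By Lemma 2.3,
$$\sum_{i\in O\setminus(H\cup R)}\delta_i(g)\le C\sum_{j\in R}\delta_j(g_j)+C\le Cd .$$
Each $\delta_i(g)$ in this sum is at most $1-c$, so Lemma 2.2 completes the proof. ∎

**Proof of Lemma 4.4.** Let $A_1\succeq P_1$ minimize $L_{P_1,v}(\alpha,\cdot)$ within $1$. For $O\in\mathcal I$, put $T=O\cap H$. Then
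$$\begin{aligned}
\operatorname{val}(O)&\le f(g\,h_{O\setminus(H\cup R)}\,h_T)&&\text{since }A_0\succeq\tau I\\
&\le f(gh_T)+Cd&&\text{by Lemmas 2.1 and 4.3}\\
&\le\log\det(P_1+M_T)+C_1(|T|+d)&&\text{by Lemma 2.4(a) and (b)}\\
&\le L_{P_1,v}(\mathbf 1_T,A_1)+C_1(|T|+d)&&\text{by (1),}
\end{aligned}$$
for an absolute constant $C_1$. The last line equals $\ell(\mathbf 1_O)$, where
$$\ell(w)=\log\det A_1+\operatorname{tr}(P_1A_1^{-1})+C_1d+\sum_{i\in H}w_i\big(C_1+\log(1+v_i^\top A_1^{-1}v_i)\big).$$
The coefficients are polynomially bounded because $A_1\succeq P_1\succeq\tau I$. Since $x$ and $\alpha$ agree on $H$,
$$\ell(x)\le L_{P_1,v}(\alpha,A_1)+C_1(|\alpha|+d)\le U_{P_1,v}(\alpha)+Cd.\qquad∎$$

**Proof of Lemma 4.5.** The set $R\setminus R'$ consists of $O(d)$ short vectors. By Lemma 2.4(a) and (c), every $M\succeq0$ satisfies
$$\log\det(P_1+M)\le f(\gamma_{A_0+M}h_{R'})+Cd\le\log\det(P_2+A_0+M)+Cd. \tag{8}$$

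We claim that the two relaxations merge as follows:
$$U_{P_1,v}(\beta)+U_{\tau I,u}(\beta)\le U_{P_2,v}(\beta)+\log\det A_0+Cd. \tag{9}$$
Let $A$ attain $U_{P_2,v}(\beta)$, so that $A\succeq P_2\succeq\tau I$. We bound the two minima on the left by evaluating them at
$$A'=P_1+A_0+A\qquad\text{and}\qquad A''=(A^{-1}+A_0^{-1})^{-1},$$
respectively.

*Determinant terms.* By (8) and $P_2\preceq A$, we have $\log\det A'\le\log\det(A+A_0)+Cd$. Also $\det A''=\det A\det A_0/\det(A+A_0)$. So
$$\log\det A'+\log\det A''\le\log\det A+\log\det A_0+Cd.$$

*Trace terms.* We have $\operatorname{tr}(P_1A'^{-1})\le d$ and $\tau\operatorname{tr}(A''^{-1})\le2d$.

*Vector terms.* Fix $i$. Write $v_i=\lambda u_i$ with $\lambda\ge1$, and put $\sigma=u_i^\top A^{-1}u_i$. Since $u_iu_i^\top\preceq A_0$,
$$v_i^\top A'^{-1}v_i\le\lambda^2u_i^\top(A+u_iu_i^\top)^{-1}u_i=\frac{\lambda^2\sigma}{1+\sigma},\qquad u_i^\top A''^{-1}u_i\le\sigma+1 .$$
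Therefore
$$(1+v_i^\top A'^{-1}v_i)(1+u_i^\top A''^{-1}u_i)\le2(1+\sigma+\lambda^2\sigma)\le4(1+v_i^\top A^{-1}v_i).$$
Take logarithms and sum with weights $\beta_i$. As $|\beta|\le|W|\le Cd$, the three estimates give (9).

By Theorem 3.1 and Lemma 4.2, the left side of (9) is at least $U_{P_1,v}(\alpha)+\log\det A_0-Cd$. Hence $U_{P_2,v}(\beta)\ge U_{P_1,v}(\alpha)-Cd$. Finally, $|J|\le|W|\le Cd$, so Lemmas 2.4 and 2.5 give
$$\operatorname{val}(R'\cup J)\ge\log\det(P_2+M_J)-Cd\ge U_{P_2,v}(\beta)-Cd\ge U_{P_1,v}(\alpha)-Cd.\qquad∎$$

## 5 Subpolytopes of Large Volume

**Proof of Theorem 1.3.** We may assume that $\operatorname{vol}(K)>0$. Lift the points to dimension $D=d+1$ as in the proof of Theorem 1.1, with indicator profiles. Since $d<D\le2d$ and $k\ge D$, by (6) it suffices to find $S$ with $|S|\le k$ and
$$Z(S)\le\Big(C\,\frac{\log(2n/D)}{\log(2k/D)}\Big)^{D/2}Z([n]). \tag{10}$$
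We will use Lemmas 2.3 and 2.4(b) with $g=1$. These versions follow by taking $g=\gamma_{\tau I}$ and letting $\tau\to0$.

Suppose first that $t=k/D\ge30$. Let $S$ minimize $Z$ among the sets of size $k$. By Lemma 2.3, some $j\in S$ has $Z(S)\ge(1-2/t)Z(S-j)$. By the optimality of $S$, every $i\notin S$ has $\delta_i(h_{S-j})\le2/t$, and therefore $\delta_i(h_S)\le4/t$.

Let $Y$ be uniform on the polytope $\{h_S=1\}$, and put $\kappa=\log(t/4)\ge2$. For every $i\in[n]$, the variable $X_i=\langle v_i,Y\rangle$ satisfies $\Pr[|X_i|\ge1]\le e^{-\kappa}$. Its tail is log-concave, so $\Pr[|X_i|\ge w]\le e^{-\kappa w}$ for $w\ge1$. Integrating,
$$\mathbb E\,e^{\kappa|X_i|/2}\le e^{\kappa/2}+e^{-\kappa/2}\le e^\kappa .$$

Put $r=\lceil\log(2n/D)/\kappa\rceil$. Let $Y'=(Y_1+\dots+Y_r)/(4r)$, where the $Y_j$ are independent copies of $Y$. Markov's inequality gives
$$\Pr[|\langle v_i,Y'\rangle|\ge1]\le e^{\kappa r}e^{-2\kappa r}\le D/(2n).$$
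The density $\nu$ of $Y'$ is even and log-concave. Lemma 2.2, applied to $\nu/\nu(0)$, gives $\int\nu h_{[n]}\ge e^{-CD}$. Hence $Z([n])\ge e^{-CD}/\nu(0)$.

Write $\operatorname{Ent}$ for differential entropy. Log-concavity gives $\operatorname{Ent}(Y')\le D-\log\nu(0)$ [BoM11]. The entropy power inequality gives
$$\operatorname{Ent}(Y')\ge\operatorname{Ent}(Y)-D\log(4\sqrt r)=\log Z(S)-D\log(4\sqrt r).$$
Together these show that $Z(S)\le(Cr)^{D/2}Z([n])$. Since $r\le C\log(2n/D)/\log(2k/D)$, we obtain (10).

Now suppose that $k<30D$. Take a set $S'$ of size $\min(n,30D)$ satisfying (10), which is either $[n]$ or comes from the first case. By Cauchy–Binet, some $S\subseteq S'$ of size $D$ has $\det M_S\ge2^{-30D}\det M_{S'}$. Lemma 2.4(b), applied to both sets, gives $Z(S)\le C^DZ(S')$. ∎

## A Preliminaries

**Theorem A.1** (Prékopa; see [BL76]). *Marginals of log-concave functions are log-concave.*

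We use two consequences. If $X$ has an even log-concave density, then $\Pr[|X|\ge t]$ is log-concave on $t\ge0$. If $\mu$ has an even log-concave density and $K$ is convex and symmetric, then $\mu(y+K)\le\mu(K)$ for all $y$.

**Theorem A.2** ([KL25] and [BL76]). *A log-concave probability density $\nu$ on $\mathbb R^d$ with covariance $\Sigma$ satisfies $(\sup\nu)^2\det\Sigma\le C^d$. If $\nu/\gamma_A$ is log-concave for some $A\succ0$, then $\Sigma\preceq(2\pi A)^{-1}$.*

**Theorem A.3** ([LV06]). *Let $g=\gamma_Ah_T$, where the eigenvalues of $A$ lie between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$. In randomized polynomial time one can estimate $Z(g)$ to inverse polynomial relative error and compute a surrogate of $g$.*

**Theorem A.4** ([BLSX26, Corollary 1.2]). *For matroids of rank at least $d$, determinant maximization has a deterministic polynomial time $e^{14d+1}$-approximation.*

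**Theorem A.5** ([MNST20, Lemmas 4.3 and 4.4], building on [AGV18]). *Let $\mathcal I_d$ be the family of independent $d$-sets of a matroid of rank at least $d$, and let $\mathcal Z=\{z:z(B)\ge0\text{ for all }B\in\mathcal I_d\}$. For all $x\ge0$,*
$$\sum_{B\in\mathcal I_d}\det\Big(\sum_{i\in B}x_iv_iv_i^\top\Big)\ge e^{-2d}\inf_{z\in\mathcal Z}\det\Big(\sum_ix_ie^{z_i}v_iv_i^\top\Big).$$

**Theorem A.6** ([Zin03]). *On a convex set of diameter $\Delta$, with affine rewards whose gradients have norm at most $\Gamma$, projected gradient ascent has average regret $O(\Gamma\Delta/\sqrt N)$ after $N$ rounds. The rewards may depend on the iterates.*

**Precision.** All positive definite matrices used by the algorithm have eigenvalues between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$. We compute convex minimizers, eigenvectors and matrix powers to polynomially many bits. In Section 3 we take $\xi$ rational and exactly in the required subspace, so feasibility is exact. The remaining errors are exponentially small and are absorbed by the slack in our estimates. By repetition, all calls to Theorem A.3 succeed together with high probability.

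## B Proofs from Section 2

**Proof of Lemma 2.1.** A change of variables gives
$$Z(ga)Z(gb)=2^d\iint g(w+y)g(w-y)\,a(w+y)\,b(w-y)\,dw\,dy .$$
As $g$ is even and log-concave, the product $g(w+y)g(w-y)$ is at most both $g(w)^2$ and $g(y)^2$. So it is at most $g(w)g(y)$.

The function $y\mapsto\int g(w)a(w+y)b(w-y)\,dw$ is even and log-concave, so it is largest at $y=0$. Hence $Z(ga)Z(gb)\le2^dZ(g)Z(gab)$. ∎

Lemmas 2.2 and 2.3 both come from the following one-dimensional inequality.

**Lemma B.1.** *Let $X$ have an even log-concave density, let $\rho$ be a profile, and put $m(\lambda)=\mathbb E\,\rho(X/\lambda)$. For $\lambda\ge1$,*
$$\frac{1-m(\lambda)}{m(\lambda)}\le\lambda^{-1/2}\,\frac{1-m(1)}{m(1)} .$$

**Proof.** Convolve $\rho$ and the density of $X$ with a narrow Gaussian, renormalize $\rho(0)$ to $1$, and pass to the limit at the end. We may then assume that $\rho(t)=e^{-\varphi(t)}$ and $\Pr[|X|\ge t]=e^{-\psi(t)}$ for $t\ge0$, where $\varphi$ and $\psi$ are smooth, convex, nondecreasing and zero at $0$.

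Put $w=e^{-\varphi-\psi}$ and $N=\int w$, with all integrals over $[0,\infty)$. Then
$$m(1)=\int\psi'w,\qquad1-m(1)=\int\varphi'w,\qquad m'(1)=\int t\,\varphi'\psi'w .$$
The functions $t$, $\varphi'$ and $\psi'$ are nonnegative and nondecreasing. The probability density $w/N$ is at most $1/N$, so its mean is at least $N/2$. Chebyshev's association inequality gives
$$m'(1)\ge N\cdot\frac N2\cdot\frac{1-m(1)}N\cdot\frac{m(1)}N=\tfrac12\,m(1)(1-m(1)).$$
Replacing $X$ by $X/\lambda$ gives $\lambda m'(\lambda)\ge\frac12m(\lambda)(1-m(\lambda))$. Integrating proves the lemma. ∎

**Proof of Lemma 2.2.** Let $Y$ have the law $\mu$ with density $g/Z(g)$. Put $X_i=\langle v_i,Y\rangle$ and $q_i(t)=\Pr[|X_i|\ge t]$. Log-concavity gives $q_i(2t)\le q_i(t)^2$.

Fix widths $w_i>0$, and let $K_w=\{y:|\langle v_i,y\rangle|\le w_i\text{ for all }i\in T\}$. Let $\xi_i$ be the integer nearest to $X_i/(4w_i)$. For $j\ge0$,
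$$\pi_{ij}:=\Pr[|\xi_i|\ge2^j]\le q_i(2^{j+1}w_i)\le q_i(2^jw_i)^2 .$$
If exactly $r$ of the events $|\xi_i|\ge2^j$ occur, then $\xi_i$ has $2^r$ possible values. A Bernoulli variable with mean $p$ has entropy at most $2\sqrt p$. So the Shannon entropy of $\xi_i$ is at most
$$\sum_{j\ge0}\big(2\sqrt{\pi_{ij}}+\pi_{ij}\log2\big)\le3\sum_{j\ge0}q_i(2^jw_i).$$

Consequently, some value of the vector $(\xi_i)_{i\in T}$ has probability at least $\exp(-3\sum_{i,j}q_i(2^jw_i))$. The points producing this value lie in a translate of $4K_w$, so $\mu(4K_w)$ is at least as large. Since $g(y/4)\ge g(y)$, we have $\mu(K_w)\ge4^{-d}\mu(4K_w)$. Thus
$$\log\mu(K_w)\ge-d\log4-3\sum_{i\in T}\sum_{j\ge0}q_i(2^jw_i).$$

Now draw the widths independently, with $\Pr[w_i\ge t]=\rho_i(t)$ for almost every $t>0$. Then $\mathbb E\,\mu(K_w)=Z(gh_T)/Z(g)$. By Lemma B.1,
$$\mathbb E\,q_i(2^jw_i)=1-\mathbb E\,\rho_i(X_i/2^j)\le2^{-j/2}\,\frac{\delta_i(g)}{1-\delta_i(g)} .$$
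Jensen's inequality and the bound $3\sum_{j\ge0}2^{-j/2}<11$ finish the proof. ∎

**Proof of Lemma 2.3.** Let $\lambda>1$. Replacing $y$ by $y/\lambda$ does not decrease any factor of $gh_T$. Expanding the product and keeping the terms with at most one increment, we get
$$\lambda^dZ(gh_T)=\int(gh_T)(y/\lambda)\,dy\ge Z(gh_T)+\sum_{i\in T}\int(gh_{T-i})(y)\big(h_i(y/\lambda)-h_i(y)\big)\,dy .$$
Let $m_i$ be the function of Lemma B.1 for the profile $\rho_i$ and the variable $\langle v_i,Y\rangle$, where $Y$ has density proportional to $gh_{T-i}$. Put $\delta_i=\delta_i(gh_{T-i})=1-m_i(1)$. Dividing by $Z(gh_T)$ gives
$$\lambda^d-1\ge\sum_{i\in T}\Big(\frac{m_i(\lambda)}{m_i(1)}-1\Big).$$
Lemma B.1 gives
$$\frac{m_i(\lambda)}{m_i(1)}\ge\frac1{1-(1-\lambda^{-1/2})\delta_i}\ge1+(1-\lambda^{-1/2})\delta_i.$$
So $\sum_i\delta_i\le(\lambda^d-1)/(1-\lambda^{-1/2})$, which tends to $2d$ as $\lambda\to1$. ∎

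**Proof of Lemma 2.4.** (a) By Jensen's inequality, $Z(g\gamma_P)/Z(g)\ge e^{-\pi\operatorname{tr}(P\Sigma)}\ge e^{-2\pi d}$. By Theorem A.2, $f(g)\le-\log\det\Sigma+Cd\le f(\gamma_P)+Cd$. So $f(g\gamma_P)$ exceeds each of $f(g)$ and $f(\gamma_P)$ by at most $Cd$. Lemma 2.1 now gives
$$f(\gamma_P\gamma_M)\le f(g\gamma_P\gamma_M)\le f(g\gamma_M)+f(g\gamma_P)-f(g)+2d\le f(g\gamma_M)+Cd .$$
Exchanging the roles of $g$ and $\gamma_P$ gives the reverse inequality.

(b) Let $p(t)$ be the marginal of $g$ under $t=\langle v_i,y\rangle$. It is even and nonincreasing in $|t|$. By (5), for every profile $\rho$, the integral $\int p\rho$ is within an absolute constant factor of $\int_{-1/2}^{1/2}p$. Both $\rho_i$ and $e^{-\pi t^2}$ are profiles, so replacing one by the other changes $f$ by at most $C$. Replace the factors of $h_T$ one at a time.

(c) Since $A-v_iv_i^\top\succeq0$, the marginal of $a\gamma_A$ has the form $p(t)e^{-\pi t^2}$, with $p$ even and log-concave. By (5), $Z(a\gamma_A)\le C\int_{-1/2}^{1/2}p$ and $Z(a\gamma_Ah_i)\ge e^{-2}\int_{-1/2}^{1/2}p$. ∎

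**Proof of Lemma 2.5.** Write $P=\sum_{j\in N}v_jv_j^\top$, where $N$ is a set of $d$ new elements. Let $\mathcal M'$ be the direct sum of the restriction $\mathcal M|W$ and the free matroid on $N$. Let $x$ equal $\beta$ on $W$ and $1$ on $N$. Then $x\in\mathcal P(\mathcal M')$.

Let $A$ attain $U_{P,v}(\beta)$, and put $s_i=v_i^\top A^{-1}v_i$. Consider the convex function
$$\Phi(z)=\log\det\sum_{i\in W\cup N}x_ie^{z_i}v_iv_i^\top.$$
Let $z^0_i=-\log(1+s_i)$ on $W$, and $z_j^0=0$ on $N$. By (2), $\Phi(z^0)=\log\det A$.

The gradient $a=\nabla\Phi(z^0)$ has coordinates $a_i=\beta_is_i/(1+s_i)$ on $W$, and $a_j=s_j\le1$ on $N$. Thus $a\le x$ and $|a|=d$. So $a$ is a convex combination of independent $d$-sets of $\mathcal M'$, and $\langle a,z\rangle\ge0$ for all $z\in\mathcal Z$. For such $z$, convexity gives
$$\Phi(z)\ge\log\det A-\langle a,z^0\rangle\ge\log\det A+\sum_{i\in W}\beta_i\log(1+s_i)-|\beta|\ge U_{P,v}(\beta)-d-|W| .$$

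By Cauchy–Binet and $x\le1$, the left side of Theorem A.5 for $\mathcal M'$ is at most $2^{|W|}\max_J\det(P+M_J)$, where $J$ ranges over the independent subsets of $W$. Hence
$$\max_J\log\det(P+M_J)\ge U_{P,v}(\beta)-3d-2|W| .$$
Theorem A.4, applied to $\mathcal M'$, finds a set $J$ within an additive $14d+1$ of this maximum. ∎
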